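\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmarginratio=1:1,top=32mm]{geometry}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\calF}{\mathcal F}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\erf}{erf}

\begin{document}

\title[Search Trees with Symmetric Deletion]{Can Deletions Improve a Search Tree? The Exact Depth under Symmetric Random Updates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Can random deletions make a binary search tree better? In 1983 Eppinger observed that they do, provided the standard deletion algorithm is made symmetric: after many random updates, search paths are shorter than in a tree built by random insertions. Knuth records this phenomenon as unexplained. We prove it and find its size. In the steady state the typical depth in a tree with $n$ keys is asymptotic to $(3\sqrt3/\pi)\log n$, against $2\log n$ in a random tree. We also describe the passage from one constant to the other. It begins after about $n$ updates, is linear in the logarithm of the number of updates, and is complete only after about $n^3$ updates.
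\end{abstract}

\maketitle

\section{Introduction}

A search tree is seldom built once and then left alone, since keys come and go. If $n$ keys are inserted in random order, the typical depth in the resulting \emph{random tree} is asymptotic to $2\log n$. What a long run of deletions and insertions does to this number is an old question in the analysis of algorithms. \citet{hibbard} introduced the standard deletion algorithm and showed that deleting a random key leaves the shape of a random tree random. \citet{knott} noticed that this property is lost as soon as another key is inserted. Repeated updates were analysed exactly for trees with at most three keys by \citet{jk}, and with four keys by \citet{baeza}. The history is told by \citet{panny}.

For large trees the evidence has come mainly from simulation. \citet{eppinger} found that Hibbard's algorithm, which always promotes the successor of the deleted key, eventually makes the tree worse than random. \citet{cm89,cm90} attributed this to a drift of coalescing nodes through the key space. They conjectured a depth of order $\sqrt n$, and proved it for a simplified model in which the deleted key is put back. Eppinger also tried alternating between Hibbard's algorithm and its mirror image. The tree then became \emph{better} than random, with about 88\% of the usual path length. An improvement was seen again by \citet{cm89} and \citet{ce}, and \citet[Section 6.2.2]{knuth} reports it as lacking a theoretical explanation. The randomized trees of \citet{sa} and \citet{mr} avoid the question: they change the algorithms so that the tree stays random, and their constant remains 2.

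We settle the question for the symmetric algorithm, whether the direction alternates or is chosen by a coin. The steady-state constant is $3\sqrt3/\pi=1.6539\ldots$, and we also find the constant after any number of updates applied to a random tree. To our knowledge, no published work identifies this constant or proves that it is smaller than 2.

Our method comes from the study of networks under attack. To prove concentration of the degree counts in a preferential attachment graph with edge deletions, \citet{gs}, building on \citet{brst}, control the increments of a Doob martingale by running two copies of the system with synchronized additions and deletions, and following the places where the copies disagree. We apply this device to the position of an external node traced backwards in time, and use it to bound the increments from below as well as from above. This shows that the traced positions behave like coalescing Brownian motions on almost all scales. Their diffusion constant is not explicit, but it cancels from the answer. The picture of coalescing nodes is due to Culberson and Munro. Replacing a walk in a random environment by a martingale is a classical idea \citep{kv}, and our density estimates are in the spirit of \citet{bg}.

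Section \ref{sec:model} defines the model and Section \ref{sec:main} states the results. Section \ref{sec:ages} describes the tree through coalescing lineages, Section \ref{sec:coupling} contains the coupling arguments, and Section \ref{sec:depth} completes the proofs. Some approximations and the Brownian computation are left to the Appendix.

Logarithms are natural. The letters $C$ and $c$ stand for positive constants that do not depend on $n$ and need not be the same in different formulas.

\section{The model}\label{sec:model}

Fix $n\ge2$. We consider binary search trees with $n$ keys in the interval $(0,n)$; the length of the interval is chosen only for convenience. The root has depth 0. The $n+1$ external nodes correspond to the pieces into which the keys cut $(0,n)$.

A \emph{right deletion} of a key $y$ is Hibbard's algorithm. If the node holding $y$ has an empty right subtree, this node is replaced by its left subtree. Otherwise $y$ is overwritten by its successor, and the node that held the successor is replaced by its right subtree. A \emph{left deletion} is the mirror image. An \emph{update} has two steps:
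\begin{itemize}
\item a key chosen uniformly among the $n$ keys is removed by a right or a left deletion;
\item a new independent key, uniform on $(0,n)$, is inserted as a leaf in the usual way.
\end{itemize}
Under the \emph{alternating rule}, which is Eppinger's, right and left deletions take turns. Under the \emph{coin rule} the directions are independent and fair. Everything below applies to both rules.

We write $D_n$ for the depth of a uniformly chosen node and $I_n$ for the internal path length, that is, the sum of the depths of all nodes.

\begin{remark}
Under the alternating rule, changing the first direction reflects the process. For the initial conditions we consider, this does not affect the laws of $D_n$ and $I_n$, so we may choose the first direction at random.
\end{remark}

\section{Main results}\label{sec:main}

The results are expressed through the constant
\[
\kappa=\frac{3\sqrt3}{4\pi}.
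\]
We begin with the steady state.

\begin{thm}\label{t:steady}
For each $n$, the law of the tree after $2m$ updates converges in total variation, as $m\to\infty$, to a limit that does not depend on the initial tree. In this steady state, as $n\to\infty$,
\[
\frac{D_n}{\log n}\to\frac{3\sqrt3}{\pi}
\qquad\text{and}\qquad
\frac{I_n}{n\log n}\to\frac{3\sqrt3}{\pi}
\qquad\text{in } L^1.
\]
\end{thm}

The experiments start from a random tree, built from $n$ independent uniform keys. The next theorem follows such a tree over time.

\begin{thm}\label{t:transient}
Apply $m=m_n\ge1$ updates to a random tree, where $\log m/\log n\to\gamma\in[0,\infty]$. Put $\beta=\min\{\max\{\gamma-1,0\},2\}$. Then both $D_n/\log n$ and $I_n/(n\log n)$ converge in $L^1$ to
\[
2-\beta\,(1-2\kappa)=
\begin{cases}
2 & \text{if } \gamma\le1,\\[2pt]
2-(\gamma-1)\bigl(1-\frac{3\sqrt3}{2\pi}\bigr) & \text{if } 1\le\gamma\le3,\\[2pt]
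\frac{3\sqrt3}{\pi} & \text{if } \gamma\ge3.
\end{cases}
\]
\end{thm}

\begin{remark}
Relative to a random tree, the limiting path length is $0.913\ldots$ after $n^2$ updates and $0.826\ldots$ in the steady state. Eppinger's 88\% lies between these values. We do not claim to predict his figure, because lower-order terms, which we do not compute, matter at the sizes that he simulated.
\end{remark}

\begin{remark}
The proof shows where the constant comes from. Measure time in units of $n$ updates. The ages of the ancestors of a typical node range from about 1 to about $n^2$, and on each side of the node there are on average $\kappa$ ancestors per unit of logarithmic age. This gives $2\cdot\kappa\cdot\log n^2$.
\end{remark}

\section{Ages and lineages}\label{sec:ages}

We run the updates in continuous time. The keys are kept in $n$ \emph{slots}, each with an independent rate 1 Poisson clock on the whole real line. When a clock rings, the key in its slot is deleted and a new key takes the slot. At any fixed time the keys are independent and uniform.

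The \emph{age} of a node is the time since it was attached to the tree; overwriting its key does not change it. The age of a key is that of the node holding it. Every node is older than its descendants, so the keys and their ages determine the tree, as the Cartesian tree of \citet{vuillemin}. In particular, \emph{a key is an ancestor of an external node if and only if it is older than all the keys between the two.}

The \emph{heir} of a deleted key is its successor in a right deletion and its predecessor in a left deletion, if there is one. Consider a right deletion of $y$. If the right subtree of $y$ is empty, the heir, if any, is an ancestor of $y$ and keeps its node. Otherwise the heir is a descendant and moves into the node of $y$. In both cases the age of the heir becomes the larger of the two ages, and no other surviving key changes its age. If there is no heir, the age of $y$ is lost. Left deletions are symmetric.

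With positive probability, $n$ consecutive updates delete the $n$ keys that were present before them, each at a moment when it has no heir. Such a run erases all earlier ages. By ergodicity, such runs occur almost surely both before and after any given time. Hence the clocks, keys and directions alone determine a stationary tree. A tree started from any state and driven by the same updates coincides with it once every clock has rung and such a run has followed. This proves the first assertion of Theorem \ref{t:steady}.

We study the stationary tree at time 0, and \emph{from now on $t\ge0$ measures time into the past}. Seen in this direction, each ring first removes the key in its slot and then inserts an independent uniform key, carrying a direction that points to its heir. The directions again alternate or are independent and fair. Let $(\calF_t)$ be the filtration of this evolution. The \emph{territory} at time $t$ of a key $z$ of the tree is the set of keys present at time $t$ whose chain of heirs leads to $z$; it includes $z$ while $z$ is present. By the rule for ages, the age $A(z)$ is the time at which the territory becomes empty.

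To remove the boundary we extend the keys to $\mathbb R$ with period $n$. A \emph{gap} is an interval between consecutive keys. A \emph{lineage} occupies one gap at each time and moves as follows.
\begin{itemize}
\item If an endpoint of its gap is removed, it occupies the merged gap.
\item If a key is inserted into its gap, it takes the part on the side opposite to the direction of that key.
\end{itemize}
Its position $X_t$ is the midpoint of its gap. The lineage \emph{from $x$} starts in the gap containing $x$. Lineages keep their order, and stay together once they meet.

By induction over the updates, the keys between the two lineages that start next to $z$ form the territory of $z$ in the periodic system. Let $\alpha(z)$ be the time at which these two lineages meet. Any two lineages then meet at the largest value of $\alpha$ among the keys that initially separate them. A true chain of heirs is a periodic chain that does not cross $0$ or $n$. Therefore
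\begin{equation}\label{e:ages}
\begin{gathered}
A(z)\le\alpha(z),\ \text{ and }\ \min\{A(z),t\}=\min\{\alpha(z),t\}\\
\text{if the gaps of these two lineages stay in $(0,n)$ until time $t$.}
\end{gathered}
\end{equation}
In the latter case the true and the periodic territories also coincide until time $t$. For an interval $U$, let $N(U,t)$ be the number of keys $z\in U$, present at time 0, with $\alpha(z)>t$.

\section{Coupling and concentration}\label{sec:coupling}

In this section we work with the periodic system. Let $n$ be large and put
\[
L=(\log n)^2,\qquad \ell=L^4,\qquad H=n^3 .
\]
A quantity is \emph{negligible} if it is $O(n^{-k})$ for every $k$, uniformly in the other parameters. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. The evolution is \emph{regular} if the following hold during $[0,H]$.
\begin{itemize}
\item[(R1)] Every clock rings in every time interval of length $L$.
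\item[(R2)] Every gap has length at most $L$, and every interval of length $L$ contains at most $2L$ keys, also between the two halves of an update.
\item[(R3)] During any time interval of length $L$, the gap of each lineage stays within distance $\ell$ of every point of the gap it occupied at the start of that interval.
\end{itemize}
By Lemma \ref{l:regular}, the stationary evolution is regular w.o.p.

A \emph{state} is a key set together with, under the alternating rule, the next direction. Call a translation invariant set of states \emph{full} if its complement has negligible stationary probability. A union bound over the updates shows that w.o.p.\ the stationary evolution is regular and stays in a given full set during $[0,H]$. By Markov's inequality, the initial states from which this happens w.o.p.\ form another full set. We say that a statement holds for \emph{typical} states if it holds uniformly on some full set. Such a statement can thus be applied conditionally at any later time up to $H$, at the price of a negligible event and of shrinking the full set. We do this only finitely many times.

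A lineage moves by at most $2n$ in one update, so negligible events make negligible contributions to all the moments we use. In particular, martingale increments that are bounded w.o.p.\ can be truncated and recentred with negligible effect. We do so without comment.

\begin{lemma}\label{l:couple}
The following hold for typical initial states.
\begin{enumerate}
\item Every lineage satisfies $|\EE X_t-X_0|\le2\ell$ for $0\le t\le H$.
\item If $X<X'$ start in the two gaps next to a key $z$, then $\EE(X'_t-X_t)\ge\ell^{-3}/2$ for $L\le t\le H$.
\end{enumerate}
\end{lemma}

\begin{proof}
We run a second copy of the system with other initial keys but with the same clocks, inserted keys and directions. The copies can disagree in a slot only until its first ring, so under (R1) they agree from time $L$ on.

(1) Give the second copy independent uniform initial keys. At time $L$ its keys are independent and uniform. They are also independent of the next direction, whose law under the alternating rule is within $e^{-2nL}$ of fair. Up to a negligible error in total variation, the second copy is therefore stationary from time $L$ on. Let $Y^y$ be its lineage started at time $L$ from the point $y$. Reflecting about $y$ and reversing all directions preserves the stationary law, so $\EE Y^y_t=y$ up to a negligible error. With $x=X_0$, condition (R3) and the ordering of lineages give, w.o.p.,
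\begin{equation}\label{e:sandwich}
Y^{x-\ell}_t\le X_t\le Y^{x+\ell}_t,\qquad t\ge L.
\end{equation}
Taking expectations proves the claim for $t\ge L$. For $t<L$ it follows from (R3).

(2) Now let the second copy have $z$ in the same slot, and independent uniform keys in the other slots. This is a translate of a stationary key set. Let $u=3\log\ell$, and let $F$ be the event that the clock of $z$ does not ring in $[0,u]$, so that $\PP(F)=\ell^{-3}$. On $F$, start two lineages at time $u$ in the gaps next to $z$. Let $\Delta$ be their distance at time $t$ in the first copy and $\Delta'$ their distance in the second. No lineage can cross $z$ while it is present, so $X'_t-X_t\ge\Delta$ on $F$.

Given $F$, the other keys of the second copy at time $u$ are still independent and uniform. The $n$ distances that correspond to the keys of one period always add up to $n$. Exchangeability of the slots and translation invariance therefore give $\EE[\Delta'\mid F]=1$.

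Let $B$ be the event that some other slot, whose initial key in one of the copies is within $2\ell$ of $z$, has not rung by time $u$. By (R2), $\PP(B\mid F)\le C\ell e^{-u}=C\ell^{-2}$. On $F\setminus B$ we have $\Delta=\Delta'$ w.o.p. Indeed, by (R3) the lineages stay until time $u+L$ in the region where the copies agree, and after that the copies agree everywhere. By part (1), the conditional expectation of $\Delta'$ given both copies up to time $u$ is at most $C\ell$ w.o.p. Hence $\EE[\Delta\mid F]\ge1-C\ell^{-1}\ge1/2$.
\end{proof}

To each lineage we attach the Doob martingale
\[
M_t=\EE[X_H\mid\calF_t],\qquad 0\le t\le H/2 .
\]
For two lineages $X\le X'$ we write $G=M'-M$. This is a nonnegative martingale that vanishes once the lineages have met. Lemma \ref{l:couple} and the Markov property show that, from a typical state, w.o.p.\ for all $t\le H/2$,
\begin{equation}\label{e:MX}
|M_t-X_t|\le2\ell,\qquad\text{and}\qquad G_t\ge\ell^{-3}/2\ \text{ if } X_t\ne X_t'.
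\end{equation}
By (R3), the increments of $M$ over time $L$ are w.o.p.\ at most $5\ell$. Azuma's inequality then gives
\begin{equation}\label{e:azuma}
\sup_{s\le t}|X_s-X_0|\le C\ell\sqrt t\quad\text{w.o.p.},\qquad L\le t\le H/2.
\end{equation}

The next two lemmas are stated for the first increments of the martingales. Their proofs use only that the remaining horizon lies between $H/2$ and $H$, so they apply conditionally to later increments as well.

\begin{lemma}\label{l:lower}
For typical states, $\EE(M_{2L}-M_0)^2\ge c\ell^{-6}$. If $0<X_0'-X_0\le n/2$, then also $\EE(G_{2L}-G_0)^2\ge c\ell^{-6}$.
\end{lemma}

\begin{proof}
We prove the second claim; the first follows by ignoring the lineage $X$. Let $k$ be the number of the first update that inserts a key into the gap of $X'$. Until then this gap contains $X_0'$. The state at time $L$ is stationary up to a negligible error. So with probability at least $c$ the interval $(X_0'-1,X_0'+1)$ is free of keys at time $L$ and receives one before time $L+1$. In that case update $k$ occurs before time $L+1$.

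Call a key \emph{near} if, modulo $n$, it is within $3\ell$ of $X_0$ or $X_0'$. Each removed or inserted key is near with conditional probability $O(\ell/n)$. Hence the probability that some two consecutive updates before time $2L$ involve more than one near key is $O(L\ell^2/n)$. It follows that the event $E$ on which all of the following hold has probability at least $c$:
\begin{itemize}
\item updates $k$ and $k+1$ occur before time $2L$ and have opposite directions;
\item of the four keys they involve, only the key inserted by update $k$ is near;
\item up to update $k+1$ the evolution is regular and the states are typical.
\end{itemize}

On $E$, exchange the keys inserted by updates $k$ and $k+1$, leaving the clocks and directions as they are. For each value of $k$ this map preserves the measure. In the new outcome the first insertion into the gap of $X'$ is made by update $k+1$, so the images for different $k$ are disjoint.

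Suppose that the lineages have not met before update $k$. Just after update $k+1$ the two outcomes have the same state and the same gap for $X$, while $X'$ lies on opposite sides of the near key. By Lemma \ref{l:couple}(2) the two values of $G$ at that time differ by at least $\ell^{-3}/2$. If the lineages have met before update $k$, then $G$ has dropped from at least $\ell^{-3}/2$ to 0. In either case $\sup_{t\le2L}|G_t-G_0|\ge\ell^{-3}/4$ in at least one of the two outcomes. This event therefore has probability at least $\PP(E)/2$, and Doob's inequality completes the proof.
\end{proof}

We now pass to longer blocks of time. Put $b=\ell^{20}$ and $W=\ell^{21}$, and define $\sigma=\sigma_n>0$ by $\sigma^2b=\EE X_b^2$, where $X$ is the lineage from 0 in the stationary evolution.

\begin{lemma}\label{l:cov}
We have $\ell^{-7}\le\sigma^2\le C\ell^2$. For typical states,
\[
\EE(M_b-M_0)^2=(1+o(1))\sigma^2b,
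\]
and if $W\le X_0'-X_0\le n/2$, then $\EE(M_b-M_0)(M_b'-M_0')=o(\sigma^2b)$.
\end{lemma}

\begin{proof}
Use the coupling from Lemma \ref{l:couple}(1). Put $x=X_0$ and $\zeta=Y^x_{L+b}-x$, and define $\zeta'$ from $X'$ in the same way. By \eqref{e:sandwich}, \eqref{e:MX} and (R3), w.o.p.
\[
|M_b-M_0-\zeta|\le5\ell+Y_b^{x+\ell}-Y_b^{x-\ell},
\]
and the right-hand side has mean at most $8\ell$. By \eqref{e:azuma}, both $M_b-M_0$ and $\zeta$ are w.o.p.\ at most $C\ell\sqrt b$ in absolute value. Replacing the martingale increments by $\zeta$ and $\zeta'$ therefore changes the two moments in the lemma by $O(\ell^2\sqrt b)=O(\ell^{12})$.

Up to a negligible error, $\EE\zeta^2=\sigma^2b$. This gives $\sigma^2\le C\ell^2$. Lemma \ref{l:lower} and orthogonality of the increments give $\EE(M_b-M_0)^2\ge c\ell^{-6}b/L$. Hence $\sigma^2b\ge\ell^{13}$, and the error $O(\ell^{12})$ is $o(\sigma^2b)$.

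For the mixed moment, consider the disjoint windows of radius $W/3$ around $X_0$ and $X_0'$. Replace each of $\zeta,\zeta'$ by 0 if the gap of its lineage leaves its window; by \eqref{e:azuma} this has a negligible effect. Each variable is now a function of the keys in its own window, and changes sign when that window is reflected and its directions are reversed. In the Poisson model of Lemma \ref{l:poisson} the product thus has mean 0. That lemma gives $|\EE\zeta\zeta'|\le CW^2(Wb)^2/n=o(1)$.
\end{proof}

The range of ages that we can handle, and the spatial scale that goes with age $a$, are
\[
a_-=\ell^{100},\qquad a_+=\frac{n^2}{\sigma^2\log n},\qquad r=r(a)=\sigma\sqrt a .
\]
Note that $\log a_-=O(\log\log n)$ and $\log a_+=2\log n+O(\log\log n)$.

\begin{prop}\label{p:bounds}
For typical states and $\ell^{99}\le a\le4a_+$,
\begin{align}
\PP\Bigl(\sup_{t\le a}|X_t-X_0|\ge Kr\Bigr)&\le Ce^{-K}+\text{negligible},&&K\ge1,\label{e:tail}\\
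\EE N(U,a)&\le C(|U|+\ell)/r,&&|U|\le n.\label{e:first}
\end{align}
If also $a\ge a_-$ and $|U|\le r$, then for each fixed $p\geq 1$,
\begin{equation}\label{e:moments}
\EE N(U,a)^p\le C_p.
\end{equation}
\end{prop}

\begin{proof}
Within a block of length $b$, both $X$ and $M$ move w.o.p.\ by at most $C\ell^{11}=o(r)$. The conditional variances of the block increments of $M$ up to time $a$ add up to at most $2r^2$. So \eqref{e:tail} follows from Freedman's inequality, stated in Appendix \ref{sec:brown}.

For \eqref{e:first}, take the two lineages next to a key $z$. We claim that
\begin{equation}\label{e:pair}
\PP(\alpha(z)>a)\le CG_0/r .
\end{equation}
We may assume that $G_0<r$. Let $\Gamma_k=G_{kb}$, and let $\theta$ be the first $k$ with $\Gamma_k=0$, $\Gamma_k\ge r$ or $k=\lfloor a/b\rfloor$. Before $\theta$, the conditional variance of the next increment is at least $\sigma^2b$ if $\Gamma_k\ge2W$, by Lemma \ref{l:cov}. It is always at least $c\ell^{-6}$, by Lemma \ref{l:lower}.

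Let $\psi(g)=g^2$ for $g\le3W$, continued linearly with slope $6W$, and put
\[
f(g)=\frac{g^2}{\sigma^2b}+\ell^7\psi(g).
\]
Both terms are convex. Before $\theta$, the first has drift at least 1 along $(\Gamma_k)$ when $\Gamma_k\ge2W$, and the second has drift at least 1 when $\Gamma_k<2W$. Since $\Gamma_\theta\le2r$ w.o.p.\ and $\EE\Gamma_\theta=G_0$, we obtain
\[
\EE\theta\le G_0\Bigl(\frac{2r}{\sigma^2b}+6\ell^{28}\Bigr)+\text{negligible}\le\frac{CG_0r}{\sigma^2b}.
\]
The last step uses $r/(\sigma^2b)\ge c\ell^{28.5}$ and $G_0\ge\ell^{-3}/2$. By \eqref{e:MX}, $\alpha(z)>a$ implies, outside a negligible event, that $\Gamma_\theta\ge r$ or $\theta=\lfloor a/b\rfloor$. Markov's inequality bounds both probabilities by $CG_0/r$, which proves \eqref{e:pair}. Summed over the keys in $U$, the values of $G_0$ telescope to at most $|U|+C\ell$. This proves \eqref{e:first}.

For \eqref{e:moments}, let $\Delta_t$ be the distance between the lineages from the two ends of $U$. Fix an integer $j\geq 2p+4$ and put $s=a/j$. A territory that is nonempty at time $t+s$ contains at time $t$ a key whose own territory lasts for a further time $s$. So \eqref{e:first}, applied at time $t$, gives w.o.p.
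\[
\PP\bigl(N(U,t+s)\ge k\mid\calF_t\bigr)\le C\sqrt{j/k}\qquad\text{on }\{\Delta_t\le4r\sqrt k\}.
\]
We use this at $t=0,s,\dots,(j-1)s$. Since $N(U,\cdot)$ is nonincreasing, \eqref{e:tail} yields
\[
\PP(N(U,a)\ge k)\le(C\sqrt{j/k})^{j}+Ce^{-\sqrt k}+\text{negligible}.
\]
As $N(U,a)\le n$, this proves \eqref{e:moments}.
\end{proof}

Let $B_1,B_2,B_3$ be independent standard Brownian motions started at $0$, $\xi$ and $\xi+\vep$, and let $T_{ij}$ be the first meeting time of $B_i$ and $B_j$. Put
\begin{equation}\label{e:q}
q(\xi,\vep)=\PP\bigl(T_{12}<T_{23},\ 1<T_{23}\le2\bigr).
\end{equation}

\begin{prop}\label{p:three}
Let $n\to\infty$, with typical initial states and $a_-/2\le a\le a_+$. Fix $\xi,\vep>0$.
\begin{enumerate}
\item Suppose that three lineages start with spacings $(\xi+o(1))r$ and $(\vep+o(1))r$. Let $T$ be the meeting time of the first two and $T'$ that of the last two. Then, for $0<t\le2$,
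\[
\PP(T'>ta)\to\erf\bigl(\vep/(2\sqrt t)\bigr),\qquad
\PP(T<T',\ a<T'\le2a)\to q(\xi,\vep).
\]
If $t_0=o(a)$, the same limits hold in probability given $\calF_{t_0}$.
\item If $a\ge a_-$ and $|U|=\vep r$, then $\limsup\EE(N(U,a)-1)^+\le C\vep^3$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Sample the three martingales at the multiples of $b$. Let $\theta$ be the first such time at which two of the lineages are within distance $2W$, or the outer two are more than $n/2$ apart. Since $r=o(n)$, the latter happens before time $3a$ with probability $o(1)$. After $\theta$, continue the martingales by independent fair steps $\pm\sigma\sqrt b$. Rescale time by $a$ and space by $r$. By Lemma \ref{l:cov} and the martingale central limit theorem of Appendix \ref{sec:brown}, the result converges, after centring at the initial position of the first lineage, to $(B_1,B_2,B_3)$.

The exit time of the limit from $\{B_1<B_2<B_3\}$ is almost surely a continuous function of the path, and only one pair meets at that time. By \eqref{e:azuma}, w.o.p.\ no lineages meet before $\theta$. By \eqref{e:first}, the pair that is close at time $\theta$ meets within a further time $\ell^{99}=o(a)$ with probability $1-o(1)$. The other pair is at a distance of order $r$, and by \eqref{e:tail} it does not meet in that time, again with probability $1-o(1)$. So, on the rescaled time interval $[0,3]$, the first meeting time and the identity of the pair converge jointly to their Brownian counterparts.

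The same argument with two lineages gives the limit for $T'$. Ties between $T$ and $T'$ do not occur, so
\[
\PP(T<T',\ a<T'\le2a)=\PP(a<T'\le2a)-\PP(T'<T,\ a<T'\le2a),
\]
and the second limit follows. By \eqref{e:tail}, the spacings change by $o(r)$ in probability before time $t_0$. This gives the conditional statement.

(2) Fix $\delta\in(0,1/2)$. Two lineages at distance $d$ remain distinct for a time $(1-\delta)a$ with probability at most
\[
\frac{d}{r\sqrt{\pi(1-\delta)}}+o(1),
\]
uniformly in $d$. To see this, pass to a subsequence along which $d/r$ converges. If the limit is 0, use \eqref{e:first}. If it is positive and finite, use part (1) and $\erf(y)\le2y/\sqrt\pi$. If it is infinite, the bound is trivial.

Apply this at time $\delta a$ to the $N(U,\delta a)$ pairs of consecutive distinct lineages that started in $U$. By Lemma \ref{l:couple}(1), their distances have total mean at most $\vep r+C\ell$, and by \eqref{e:first} their number has bounded mean. Letting $n\to\infty$ and then $\delta\to0$ gives $\limsup\EE N(U,a)\le\vep/\sqrt\pi$. On the other hand, by part (1),
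\[
\PP(N(U,a)\ge1)\to\erf(\vep/2)\ge\vep/\sqrt\pi-C\vep^3 .
\]
Subtracting proves the claim.
\end{proof}

\section{Depth asymptotics}\label{sec:depth}

We return to the tree. Choose a key uniformly, and let $D_n^*$ be the depth of the external node immediately to its right. Then $D_n^*\ge D_n$. The external path length exceeds the internal one by $2n$, so $\EE(D_n^*-D_n)\le2$. Moreover $I_n/n$ is the conditional expectation of $D_n$ given the tree. It is therefore enough to prove both theorems for $D_n^*$.

Let $x\in(0,n)$ be the midpoint of the chosen external node; we include $x$ in $\calF_0$. Write $R(s,t)$ for the number of its ancestors with ages in $(s,t]$. This variable is $\calF_t$-measurable. The main step is to count the ancestors on one scale of ages.

\begin{prop}\label{p:scale}
Let $a_-\le a\le a_+$, and condition on a typical initial state and on $x$. For each fixed $p$ we have $\EE R(a,2a)^p\le C_p$. If $\min\{x,n-x\}/r\to\infty$ and $t_0/a\to0$, then
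\[
\EE[R(a,2a)\mid\calF_{t_0}]\to2\kappa\log2\qquad\text{in }L^2 .
\]
\end{prop}

\begin{proof}
By symmetry it suffices to treat the number $R^+$ of these ancestors to the right of $x$, with limit $\kappa\log2$.

Let $K_*$ be the least integer $K\ge1$ such that either $x+3Kr\ge n$, or the gaps of the lineages from $x+Kr$ and $x+2Kr$ stay within $Kr/4$ of these points until time $2a$. In the second case the two lineages remain distinct and inside $(0,n)$. By \eqref{e:ages}, some key between them is then older than $2a$, and no key beyond it is counted in $R^+$. So in both cases
\[
R^+\le N\bigl((x,x+3K_*r),a\bigr).
\]
By \eqref{e:tail}, $\PP(K_*>K)\le Ce^{-cK}$ up to a negligible term. By \eqref{e:moments}, the $L^{2p}$ norm of $N((x,x+3Kr),a)$ is at most $C_pK$. Summing over the values of $K_*$ with the Cauchy--Schwarz inequality gives
\begin{equation}\label{e:trunc}
\EE\bigl[(R^+)^p;\,K_*>K\bigr]\le C_pe^{-cK}+\text{negligible},\qquad K\ge0 .
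\end{equation}
The case $K=0$ is the first assertion.

For the second assertion, fix an integer $K$ and an $\vep>0$ such that $3K/\vep$ is an integer. Let $R_K$ count the keys $z\in(x,x+3Kr)$ for which $\alpha(z)$ lies in $(a,2a]$ and exceeds all values of $\alpha$ between $x$ and $z$. With probability $1-o(1)$, the lineages from this interval stay inside $(0,n)$ until time $2a$. On that event, \eqref{e:ages} gives $R_K\le R^+$, with equality if $K_*\le K$. By \eqref{e:trunc} and \eqref{e:moments},
\[
\limsup\EE|R^+-R_K|\le Ce^{-cK}.
\]

Cut the interval into cells $U_j=(x+j\vep r,\,x+(j+1)\vep r]$, $0\le j<3K/\vep$. Let $R_{K,\vep}$ be the number of cells in which the key with the largest $\alpha$ is counted in $R_K$. Then
\[
0\le R_K-R_{K,\vep}\le\sum_j\bigl(N(U_j,a)-1\bigr)^+ ,
\]
and by Proposition \ref{p:three}(2) the right-hand side has mean at most $CK\vep^2+o(1)$.

Cell $j$ is counted in $R_{K,\vep}$ exactly when the lineages from $x$ and from the two ends of the cell satisfy $T<T'$ and $a<T'\le2a$. Here $T=0$ if $j=0$. By Proposition \ref{p:three}(1),
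\[
\EE[R_{K,\vep}\mid\calF_{t_0}]\to\sum_{0\le j<3K/\vep}q(j\vep,\vep)\qquad\text{in }L^1.
\]
By Lemma \ref{l:brown}, the sum tends to $\kappa\log2$ as $\vep\to0$ and then $K\to\infty$. This proves convergence in $L^1$, and the moment bound upgrades it to $L^2$.
\end{proof}

We now add up the scales. Call $x$ \emph{central} if $\min\{x,n-x\}\ge n/(\log n)^{1/4}$. This has probability $1-o(1)$.

\begin{prop}\label{p:sum}
In the stationary tree, uniformly in $a_-\le a\le a_+$,
\[
\EE\bigl|R(0,a)-2\kappa\log a\bigr|=o(\log n).
\]
Moreover, $\EE N((0,n),a_+/2)\le C\sqrt{\log n}$.
\end{prop}

\begin{proof}
The last claim is \eqref{e:first}. For the first, put $R_i=R(2^ia_-,2^{i+1}a_-)-2\kappa\log2$ for those $i\ge0$ with $2^{i+1}a_-\le a$. There are $O(\log n)$ such variables, and they are bounded in $L^2$.

Suppose that $x$ is central. Then $\min\{x,n-x\}/r\to\infty$ on all these scales. Conditioning on $\calF_{2^{i+1}a_-}$ and using Proposition \ref{p:scale}, we find for every $\eta>0$ a number $Q$ such that $|\EE R_iR_j|\le\eta$ whenever $j\ge i+Q$ and $n$ is large. Hence $\EE(\sum_iR_i)^2=o((\log n)^2)$. The other values of $x$, and the last incomplete scale, are handled by the moment bound. Therefore
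\begin{equation}\label{e:middle}
\EE\bigl|R(a_-,a)-2\kappa\log a\bigr|=o(\log n).
\end{equation}

It remains to show that $\EE R(0,a_-)=o(\log n)$. Let $V=10\ell a_-$. Under (R3) no gap of a lineage moves by more than $V/10$ before time $a_-$. The argument at the start of the preceding proof, applied to the lineages from $x\pm V/8$ and $x\pm3V/8$, shows that the ancestors of age at most $a_-$ then lie within $V/2$ of $x$. So $R(0,a_-)\le CV$ w.o.p. Together with \eqref{e:middle} and the last claim, this gives the crude bound
\begin{equation}\label{e:crude}
\EE D_n^*\le C(\log n)^{808}.
\end{equation}

We apply \eqref{e:crude} to a much smaller tree, with $n'=\lceil V^6\rceil$ keys. In each of the two systems, look at the window of radius $V$ around the chosen key during the time $[0,a_-]$. By Lemma \ref{l:poisson}, the systems can be coupled so that, except with probability $CV^4/n'\le CV^{-2}$, the windows lie inside $(0,n)$ and $(0,n')$ and have the same contents up to translation.

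Suppose that this happens and that the larger system is regular. Then the lineages started within $V/2$ of $x$ stay in the window and are the same in both systems. By \eqref{e:ages}, the two external nodes have the same number of ancestors of age at most $a_-$. Consequently
\[
\EE R(0,a_-)\le\EE D_{n'}^*+CV\cdot V^{-2}+o(1)\le C(\log\log n)^{808}=o(\log n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:steady}]
The steady state was constructed in Section \ref{sec:ages}. By \eqref{e:ages},
\[
0\le D_n^*-R(0,a_+)\le N((0,n),a_+/2).
\]
Since $\log a_+\sim2\log n$, Proposition \ref{p:sum} gives $D_n^*/\log n\to4\kappa=3\sqrt3/\pi$ in $L^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:transient}]
Let $\tau$ be the time of the $m$th update of the backward evolution, and put $t=m/n$. On the keys present at time $\tau$, build a random tree by ordering their ages independently and uniformly at random. Then run the $m$ updates forwards. The result has the required law.

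Keys with $A(z)\le\tau$ have the same ages as in the stationary tree. Every other key is older than all of these, and inherits the largest initial age in its territory at time $\tau$. Hence
\[
D_n^*=R(0,\tau)+J^++J^-,
\]
where $J^\pm$ count the ancestors with $A(z)>\tau$ on the two sides of $x$.

W.o.p.\ $\tau\le2\max\{t,a_-\}$, and $\tau\ge t/2$ if $t\ge a_-$. Proposition \ref{p:sum} and monotonicity of $R(0,\cdot)$ give $R(0,\tau)/\log n\to2\kappa\beta$ in $L^1$. It remains to show that $J^+/\log n\to1-\beta/2$ in $L^1$. If $t\ge a_+$, then $\beta=2$ and $J^+\le N((0,n),a_+/2)$ w.o.p., so the claim holds. We therefore assume that $t<a_+$, and put $a=2\max\{t,a_-\}$ and $r=r(a)$. Then $\log r=(\beta/2+o(1))\log n$.

List the keys to the right of $x$ with $A(z)>\tau$ from left to right. Let $w_i$ be the size of the territory of the $i$th of them at time $\tau$, and let $S_i=w_1+\dots+w_i$. This key is an ancestor exactly when the oldest of the $S_i$ initial keys in the first $i$ territories lies in the $i$th. Given the backward evolution, these record events are independent and have probabilities $w_i/S_i$. So the conditional mean of $J^+$ is
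\[
\mu=\sum_i\frac{w_i}{S_i}\le1+\sum_{i\ge2}\log\frac{S_i}{S_{i-1}}\le1+\log n,
\]
and its conditional variance is at most $\mu$. It thus suffices to prove that $\mu=\log(n/r)+o(\log n)$ in probability for central $x$.

For the lower bound we may assume that $r\le n/\ell$. By \eqref{e:tail}, w.o.p.\ no lineage moves by more than $rL$ before time $a$. By (R2), all $w_i$ are then at most $CrL$. Also, the lineages from $x$ and $(x+n)/2$ stay inside $(0,n)$ and have at least $n/\ell$ keys between them, so the last $S_i$ is at least $n/\ell$. Whenever $S_{i-1}\ge rL^2$ we have $w_i/S_i\ge(1-o(1))\log(S_i/S_{i-1})$. Hence
\[
\mu\ge(1-o(1))\log\frac{n}{2\ell rL^2}=\log(n/r)-o(\log n).
\]

For the upper bound, the estimate $\mu\le1+\log n$ is enough if $t<a_-$. Otherwise let $K=(\log n)^{1/8}$. With probability $1-o(1)$, the lineages from $x$ and $x+Kr$ move by less than $Kr/4$ before time $a$. They then stay inside $(0,n)$, and the territories of the keys in $(x,x+Kr)$ contain at least $r/L$ keys in total. On this event, w.o.p.,
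\[
\mu\le N\bigl((x,x+Kr),a/4\bigr)+\log(nL/r).
\]
By \eqref{e:first}, the first term has mean $O(K)=o(\log n)$. This completes the proof.
\end{proof}

\appendix

\section{Approximations}

\begin{lemma}\label{l:regular}
The stationary evolution is regular w.o.p.
\end{lemma}

\begin{proof}
Condition (R1) follows from a union bound over the slots and over consecutive time intervals of length $L/2$. Before, during and after each update the keys are $n$ or $n-1$ independent uniform points. So (R2) follows from binomial tail bounds and a union bound over the updates.

Assume (R2), and let $k=\lceil3L^2\rceil$. The left endpoint of the gap of a lineage moves to the right only by jumping, over a distance of at most $L$, to a newly inserted key. Suppose that it gains more than $(k+1)L$ within time $L$. Its successive record positions then give $k+1$ insertions at increasing times within a time span $L$, each at most $L$ to the right of the previous one. Modulo $n$, the insertions form a Poisson process of unit intensity in space and time. The expected number of such chains is therefore at most
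\[
nH\,\frac{L^{2k}}{k!}\le nH(e/3)^k,
\]
which is negligible. The same holds for leftward moves of the right endpoint. Since $(k+3)L\le\ell$, this proves (R3).
\end{proof}

In the \emph{Poisson model}, the initial keys form a Poisson process of unit intensity, and so do the insertions in space and time. All keys have independent standard exponential lifetimes, and the inserted keys have independent fair directions.

\begin{lemma}\label{l:poisson}
Let $U$ be a union of intervals modulo $n$, of total length $w\ge1$, and let $s\ge1$. In the stationary evolution, record the positions of the keys present in $U$ during $[0,s]$, their insertion and removal times within $[0,s]$, and the directions of those inserted. The law of this record is within $C(ws)^2/n$, in total variation, of its law in the Poisson model. The same is true if one slot starts at a prescribed point of $U$ and the Poisson model has an extra initial key there.
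\end{lemma}

\begin{proof}
We may assume that $(ws)^2\le n/4$. First ignore the directions. The slots contribute independent point processes. The number of points from one slot is binomial, with success probability $w/n$ and with one plus a Poisson($s$) number of trials. Its squared mean and its second factorial moment are $O((ws/n)^2)$. As in the argument of \citet{lecam}, each contribution is therefore within $C(ws/n)^2$ of the Poisson process with the same mean measure. These mean measures add up to that of the Poisson model. Prescribing one initial key changes the error by $O(ws/n)$. This proves the lemma for the coin rule.

For the alternating rule, condition on the histories of the slots that contribute. Except with probability $O(ws/n)$, at least $n/2$ slots do not contribute. Their rings form a Poisson process of rate at least $n/4$. The parity of the number of these rings in a time interval of length $\Delta$ is within $e^{-n\Delta/2}$ of fair, independently for disjoint intervals. The insertions into $U$ form a Poisson process of rate $w$, so the sum of $e^{-n\Delta/2}$ over the intervals that precede them has mean at most $Cw^2s/n$. Up to this error, their directions are independent and fair.
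\end{proof}

\section{Martingales and three Brownian motions}\label{sec:brown}

We used two classical theorems. The first is the inequality of \citet{freedman}. If a martingale starts at 0, has increments bounded by $B$, and has conditional variances with sum at most $v$, then its maximal absolute value reaches $\lambda$ with probability at most $2\exp\{-\lambda^2/(2v+2B\lambda/3)\}$.

The second is the martingale central limit theorem \citep[Theorem 7.1.4]{ek}. Suppose that a sequence of $\mathbb R^d$-valued martingales starts at 0, that the jumps are bounded by constants tending to 0, and that the predictable covariance matrices at each time $t$ converge in probability to $t$ times the identity. Then the martingales converge in law to a standard Brownian motion.

Finally, we compute the constant. The proof uses the path switching of \citet{km}.

\begin{lemma}\label{l:brown}
The function $q$ in \eqref{e:q} satisfies
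\[
\lim_{K\to\infty}\ \lim_{\vep\to0}\sum_{0\le j<K/\vep}q(j\vep,\vep)=\frac{3\sqrt3}{4\pi}\log2 .
\]
\end{lemma}

\begin{proof}
Let $E_{ij}$ be the event that $1<T_{ij}\le2$ and that, at time $T_{ij}$, the third motion lies below the meeting point. We claim that, for $\xi>0$,
\begin{equation}\label{e:switch}
\PP(T_{23}<T_{12},\ 1<T_{23}\le2)=\PP(E_{23})-\PP(E_{13})+\PP(E_{12}).
\end{equation}
Suppose that $B_2$ and $B_3$ are the first to meet. Then $E_{23}$ occurs exactly when $1<T_{23}\le2$, and switching these two paths after their meeting exchanges $E_{13}$ and $E_{12}$. Suppose instead that $B_1$ and $B_2$ are the first to meet. Then $E_{12}$ fails, and switching these paths exchanges $E_{23}$ and $E_{13}$. Switching preserves the law by the strong Markov property, so \eqref{e:switch} follows.

The meeting time of two motions at distance $d$ has density
\[
h_t(d)=\frac{d}{2\sqrt\pi\,t^{3/2}}\,e^{-d^2/(4t)} .
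\]
It is independent of the process given by their midpoint minus the third motion, which has standard deviation $s_t=\sqrt{3t/2}$ at time $t$. Write $\Phi$ and $\varphi$ for the standard normal distribution function and density. Subtracting \eqref{e:switch} from $\PP(1<T_{23}\le2)$ gives $q(\xi,\vep)=\int_1^2g_t(\xi,\vep)\,dt$, where
\[
g_t(\xi,\vep)=h_t(\vep)\,\Phi\Bigl(-\frac{2\xi+\vep}{2s_t}\Bigr)
+h_t(\xi+\vep)\,\Phi\Bigl(\frac{\vep-\xi}{2s_t}\Bigr)
-h_t(\xi)\,\Phi\Bigl(-\frac{\xi+2\vep}{2s_t}\Bigr).
\]
This also holds for $\xi=0$, where $g_t(0,\vep)=h_t(\vep)$. The function $g_t$ is smooth and $g_t(\xi,0)=0$. The sums in the lemma are therefore Riemann sums, and their iterated limit is $\int_1^2\int_0^\infty\partial_\vep g_t(\xi,0)\,d\xi\,dt$. Here
\[
\partial_\vep g_t(\xi,0)=h_t'(0)\,\Phi\Bigl(-\frac{\xi}{s_t}\Bigr)+h_t'(\xi)\,\Phi\Bigl(-\frac{\xi}{2s_t}\Bigr)+\frac{3}{2s_t}\,h_t(\xi)\,\varphi\Bigl(\frac{\xi}{2s_t}\Bigr).
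\]
Integrating the middle term by parts, we get
\[
\int_0^\infty\partial_\vep g_t(\xi,0)\,d\xi
=\frac{h_t'(0)\,s_t}{\sqrt{2\pi}}+\frac2{s_t}\int_0^\infty h_t(\xi)\,\varphi\Bigl(\frac{\xi}{2s_t}\Bigr)d\xi
=\frac{\sqrt3}{4\pi t}+\frac{\sqrt3}{2\pi t}=\frac{3\sqrt3}{4\pi t}.
\]
Integration over $1\le t\le2$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Baeza-Yates(1989)]{baeza}
R.~A. Baeza-Yates (1989). A trivial algorithm whose analysis is not: a continuation. \emph{BIT} 29, 378--394.

\bibitem[Bollob\'as et~al.(2001)]{brst}
B. Bollob\'as, O. Riordan, J. Spencer and G. Tusn\'ady (2001). The degree sequence of a scale-free random graph process. \emph{Random Structures Algorithms} 18, 279--290.

\bibitem[Bramson and Griffeath(1980)]{bg}
M. Bramson and D. Griffeath (1980). Asymptotics for interacting particle systems on $\mathbb Z^d$. \emph{Z. Wahrsch. Verw. Gebiete} 53, 183--196.

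\bibitem[Culberson and Evans(1994)]{ce}
J. Culberson and P.~A. Evans (1994). Asymmetry in binary search tree update algorithms. Technical report, Department of Computing Science, University of Alberta.

\bibitem[Culberson and Munro(1989)]{cm89}
J. Culberson and J.~I. Munro (1989). Explaining the behaviour of binary search trees under prolonged updates: a model and simulations. \emph{Comput. J.} 32, 68--75.

\bibitem[Culberson and Munro(1990)]{cm90}
J. Culberson and J.~I. Munro (1990). Analysis of the standard deletion algorithms in exact fit domain binary search trees. \emph{Algorithmica} 5, 295--311.

\bibitem[Eppinger(1983)]{eppinger}
J.~L. Eppinger (1983). An empirical study of insertion and deletion in binary search trees. \emph{Comm. ACM} 26, 663--669.

\bibitem[Ethier and Kurtz(1986)]{ek}
S.~N. Ethier and T.~G. Kurtz (1986). \emph{Markov Processes: Characterization and Convergence}. Wiley, New York.

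\bibitem[Freedman(1975)]{freedman}
D.~A. Freedman (1975). On tail probabilities for martingales. \emph{Ann. Probab.} 3, 100--118.

\bibitem[Gong and Samorodnitsky(2026)]{gs}
X. Gong and G. Samorodnitsky (2026). How robust is scale-free structure? Phase transitions in preferential attachment model under attack. arXiv:2609.10839.

\bibitem[Hibbard(1962)]{hibbard}
T.~N. Hibbard (1962). Some combinatorial properties of certain trees with applications to searching and sorting. \emph{J. ACM} 9, 13--28.

\bibitem[Jonassen and Knuth(1978)]{jk}
A.~T. Jonassen and D.~E. Knuth (1978). A trivial algorithm whose analysis isn't. \emph{J. Comput. System Sci.} 16, 301--322.

\bibitem[Karlin and McGregor(1959)]{km}
S. Karlin and J. McGregor (1959). Coincidence probabilities. \emph{Pacific J. Math.} 9, 1141--1164.

\bibitem[Kipnis and Varadhan(1986)]{kv}
C. Kipnis and S.~R.~S. Varadhan (1986). Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. \emph{Comm. Math. Phys.} 104, 1--19.

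\bibitem[Knott(1975)]{knott}
G.~D. Knott (1975). \emph{Deletion in Binary Storage Trees}. Ph.D. thesis, Stanford University.

\bibitem[Knuth(1998)]{knuth}
D.~E. Knuth (1998). \emph{The Art of Computer Programming, Vol. 3: Sorting and Searching}, 2nd ed. Addison-Wesley, Reading.

\bibitem[Le~Cam(1960)]{lecam}
L. Le~Cam (1960). An approximation theorem for the Poisson binomial distribution. \emph{Pacific J. Math.} 10, 1181--1197.

\bibitem[Mart\'{\i}nez and Roura(1998)]{mr}
C. Mart\'{\i}nez and S. Roura (1998). Randomized binary search trees. \emph{J. ACM} 45, 288--323.

\bibitem[Panny(2010)]{panny}
W. Panny (2010). Deletions in random binary search trees: a story of errors. \emph{J. Statist. Plann. Inference} 140, 2335--2345.

\bibitem[Seidel and Aragon(1996)]{sa}
R. Seidel and C.~R. Aragon (1996). Randomized search trees. \emph{Algorithmica} 16, 464--497.

\bibitem[Vuillemin(1980)]{vuillemin}
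J. Vuillemin (1980). A unifying look at data structures. \emph{Comm. ACM} 23, 229--239.

\end{thebibliography}

\end{document}
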